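\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathfrak h}
\newcommand{\g}{\mathfrak g}
\newcommand{\uu}{\mathfrak u}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vir}{\mathrm{Vir}}

\begin{document}

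\begin{center}
{\LARGE Freely generated vertex algebras and\\[4pt] non-crystallographic Coxeter groups}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
To each of the Coxeter groups $H_2$, $H_3$, $H_4$, $I_2(8)$, $I_2(12)$ we attach a simple unitary vertex algebra, freely generated by fields whose weights are the degrees of the group. These algebras have irrational central charges and are not quantum Hamiltonian reductions. We also prove a converse. Take an indecomposable system of $\ell$ independent exponential screening operators on $\ell$ free bosons, none of whose momenta has non-negative rational norm. Then the joint kernel is a Virasoro algebra, a principal $W$-algebra, one of these five algebras, or a Galois conjugate of one of them.
\end{abstract}

\section{Introduction}

Zamolodchikov's algebra $W_3$ \cite{Za} was the first example of a freely generated vertex algebra with non-linear commutation relations. De Sole and Kac \cite{DK} showed that graded freely generated vertex algebras correspond to non-linear Lie conformal algebras, with a view to their classification. The main source of examples is quantum Hamiltonian reduction \cite{FF,KW}. Bowcock and Watts \cite{BW} gave a reason for this: under suitable hypotheses, a family of such algebras with a classical limit determines a finite-dimensional Lie algebra with an $sl_2$-triple.

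Little is known in the absence of a classical limit. By solving the Jacobi identity directly, it was found in \cite{Bo,BFK,KaW1} that an algebra with generators of weights $2,5$ exists for $c=134\pm60\sqrt5$, and one with generators of weights $2,8$ for $c=350\pm252\sqrt2$. The computation was continued in \cite{EHH} up to weights $2,11$. No further irrational value appeared, and weight $12$ was out of reach. To our knowledge the two examples have remained unexplained.

We show that they belong to a list of five exceptional algebras. The other three appear to be new. Their generators have weights
$$
(2,12),\qquad (2,6,10),\qquad (2,12,20,30),
$$
which are the degrees of the symmetry groups of the dodecagon, the icosahedron and the 600-cell.

The construction has a simple commutative model. Let $\Gamma$ be a finite Coxeter group acting on $\h$, with simple roots $\alpha_i$. Then
$$
S(\h)^\Gamma=\bigcap_i\ \C[\alpha_i^2]\otimes S(\alpha_i^\perp),
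$$
and by Chevalley's theorem this algebra is freely generated. Now replace $S(\h)$ by the Heisenberg vertex algebra, and $\alpha_i^2$ by a Virasoro element, which depends on a parameter $b_i$. The intersection becomes the joint kernel of screening operators. For a Weyl group and suitable $b_i$ it is a principal $W$-algebra \cite{FF}. We prove that Chevalley's theorem also survives for five non-crystallographic groups, at isolated values of the parameters (Theorem \ref{main}). For $H_2,H_3,H_4$ each $b_i^2$ is the golden ratio.

We then prove that there are no other cases (Theorem \ref{converse}). For classical exponential systems the corresponding problem leads only to Cartan matrices \cite{SY}. The quantum problem was posed by Litvinov and Spodyneiko \cite{LS}, who treated systems with a current of weight $3$ and announced results for weight $4$. We make no assumption on the weights. We do exclude momenta of non-negative rational norm, among them the fermionic screenings of \cite{LS}. All Toda systems with real couplings are covered. Affine Toda theories related to non-crystallographic groups were studied from a different point of view in \cite{FK}.

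The hard part is existence, since there is no Lie algebra to reduce and no parameter in which to degenerate. We use instead the reflection operators of Liouville theory \cite{ZZ}, which in type $A$ satisfy the Yang--Baxter equation \cite{MO}. We prove that they satisfy the braid relations of the exceptional dihedral groups. A determinant count then produces the second generator in rank two, and a depth argument on $\h/\Gamma$ gives ranks three and four. No computer calculation is used.

The paper is organized as follows. Section 2 contains the definitions and the known facts that we need. In Section 3 we state the existence theorem. Its proof occupies Sections 4 and 5. The classification theorem is stated and proved in Section 6.

\section{Definitions of screening systems and their $W$-algebras}

Let $\h$ be a complex vector space of dimension $\ell$ with a non-degenerate symmetric form. Let $\pi$ be the Heisenberg vertex algebra generated by $\h$, with $[a\,_\lambda\,a']=(a,a')\lambda$ and translation operator $T$. Its underlying space $F=S(\bigoplus_{n>0}\h_{-n})$ is graded by the level. We put $p(n)=\dim F_n$, so that $p(n)=0$ for $n<0$.

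\begin{definition}
A \emph{screening system} is a basis $\beta_1,\dots,\beta_\ell$ of $\h$ with $(\beta_i,\beta_i)\notin\Q_{\geq0}$ for all $i$. Its \emph{graph} joins $i\neq j$ when $(\beta_i,\beta_j)\ne0$. The system is \emph{indecomposable} if its graph is connected.
\end{definition}

Write $\beta_i=b_i\alpha_i$ with $(\alpha_i,\alpha_i)=-2$, so that $b_i^2\notin\Q_{\le0}$. Put
$$
\theta_{ij}=(\alpha_i,\alpha_j),\qquad Q_i=b_i+b_i^{-1},\qquad s_i(\mu)=\mu+(\alpha_i,\mu)\alpha_i ,
$$
and define $\rho\in\h$ by $(\alpha_i,\rho)=Q_i$ for all $i$.

For $P\in\h$ let $F(P)$ be the Fock module, with underlying space $F$, on which $a_0=(a,P-\rho)$. Thus $\pi=F(\rho)$. We write $Y_P(v)=Y_P(v,z)$ for the field of $v\in\pi$ on $F(P)$. The vertex operator from $F(P)$ to the completion of $F(P+\mu)$ is
$$
e^\mu(z)=z^{(\mu,P-\rho)}\exp\Big(\sum_{n>0}\frac{\mu_{-n}}nz^n\Big)\exp\Big(-\sum_{n>0}\frac{\mu_{n}}nz^{-n}\Big).
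$$
If $\gamma=b_i^{\pm1}\alpha_i$ and $(\alpha_i,P)=Q_i$, we have the \emph{screening operator}
$$
S_\gamma=\Res e^\gamma(z):\ F(P)\to F(P+\gamma).
$$
As an operator on $F$ it is independent of $P$ and lowers the level by one.

\begin{definition}
The \emph{$W$-algebra} of a screening system is $W=\bigcap_i\Ker S_{\beta_i}\subset\pi$.
\end{definition}

Let $\pi_i\subset\pi$ be the subalgebra generated by $\alpha_i^\perp$ and the Virasoro element
$$
L^i=-\tfrac14:\!\alpha_i\alpha_i\!:+\tfrac12Q_iT\alpha_i .
$$
It is freely generated by $L^i$ and a basis of $\alpha_i^\perp$. For $\gamma=b_i^{\pm1}\alpha_i$ the field $e^\gamma(z)$ is primary of weight one for $L^i$. Hence $S_\gamma$ is a homomorphism of $\pi_i$-modules, and it vanishes on $\pi_i$. If $u_k$ is an orthonormal basis of $\h$, the conformal vector
\begin{equation}\label{cc}
L=\tfrac12\sum_k:\!u_ku_k\!:-\,T\rho,\qquad c=\ell-12(\rho,\rho),
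\end{equation}
lies in every $\pi_i$. We denote by $\Vir\subset W$ the subalgebra that it generates.

The top vector of $F(P)$ has $L^i_0$-eigenvalue $\Delta_i(P)=(Q_i^2-x^2)/4$, where $x=(\alpha_i,P)$. Let $M_i(P)$ be the tensor product of the Virasoro Verma module of this weight with the Fock module of $\alpha_i^\perp$ of momentum $P-\rho$. Let $\varphi_i(P):M_i(P)\to F(P)$ be the natural homomorphism of $\pi_i$-modules. We use three standard facts \cite{TK,IK}.
\begin{enumerate}
\item[(F1)] In PBW bases, $\varphi_i(P)$ is a polynomial function of $x$. Its determinant on level $n$ is a non-zero constant times
$$\prod_{r,r'\ge1}\big(x-rb_i-r'b_i^{-1}\big)^{p(n-rr')}.$$
\item[(F2)] If $x\ne\pm(rb_i+r'b_i^{-1})$ for all $r,r'\ge1$, then $M_i(P)\simeq F(P)$ is irreducible.
\item[(F3)] A non-zero singular vector of level $N$ in a Virasoro Verma module has non-zero coefficient at $L_{-1}^N$.
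\end{enumerate}

\begin{lemma}[cf.\ \cite{KaW2}]\label{kernel}
For $\gamma=b_i^{\pm1}\alpha_i$ the operator $S_\gamma$ is surjective with kernel $\pi_i$. In particular $W=\bigcap_i\pi_i$, and $W$ does not change if some $b_i$ are inverted.
\end{lemma}
\begin{proof}
The module $F(\rho+\gamma)$ is irreducible by (F2), since $x=\pm(b_i^{-1}-b_i)$ and $b_i^2\notin\Q_{\le0}$. As $S_\gamma\alpha_i\neq0$, the map is onto. Its kernel has dimension $p(n)-p(n-1)$ on level $n$, and so does $\pi_i$.
\end{proof}

Let $\pi^{\ge n}$ be the span of the normally ordered monomials containing at least $n$ derivatives. The associated graded algebra $A=\gr\pi=\bigoplus_nA^n$ is the algebra of differential polynomials on $\h$, with $A^0=S(\h)=\C[\h]$. For a non-isotropic vector $\alpha$ let $A_\alpha$ be the differential subalgebra generated by $\alpha^2$ and $\alpha^\perp$. We put $A_i=A_{\alpha_i}$, so that $\gr\pi_i=A_i$.

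Let $\Gamma$ be a finite Coxeter group acting on $\h$ by orthogonal reflections, possibly with fixed vectors, and let $X=\h/\Gamma$. The differential subalgebra $B=B(\Gamma)\subset A$ generated by $\C[X]$ is the algebra of differential polynomials in the basic invariants. For every $n$ and every root $\alpha$, the $\C[X]$-modules $A^n$, $A_\alpha^n$, $B^n$ are free of finite rank.

We shall need their completions at a point $\xi\in X$. An element of $\widehat{A}^n$ is a family $(a_y)$ of formal germs at the points $y\in\h$ over $\xi$. The map $\h/\Gamma_y\to X$ is \'etale at the image of $y$, and jet algebras commute with \'etale base change. This gives the following description.
\begin{enumerate}
\item[(E)] $\widehat B^n$ consists of the $\Gamma$-invariant families such that each $a_y$ lies in the completion of $B(\Gamma_y)^n$. Likewise $\widehat A^n_\alpha$ consists of the $s_\alpha$-invariant families such that $a_y$ lies in the completion of $A^n_\alpha$ whenever $s_\alpha y=y$.
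\end{enumerate}
Recall also that the associated primes of a finitely generated $\C[X]$-module of projective dimension $\le d$ have height $\le d$.

\begin{lemma}\label{upper}
(a) The intersection of the $A_\alpha$ over the simple roots of $\Gamma$ is $B$.

(b) Suppose that the $\alpha_i$ of a screening system are the simple roots of $\Gamma$. Then $\gr W\subset B$. If $\gr W$ contains the basic invariants, then $\gr W=B$, and $W$ is freely generated by homogeneous lifts of them.
\end{lemma}
\begin{proof}
Clearly $B$ lies in the intersection. An element $a\in A^n$ of the intersection is $\Gamma$-invariant, hence lies in $A_\alpha$ for every root $\alpha$. By (E) its class in $A^n/B^n$ is supported in codimension $\ge2$. This module has projective dimension $\le1$, so the class is zero. This proves (a) and the inclusion in (b). Finally, the ordered monomials in the lifts and their derivatives have leading terms which form a basis of $B$.
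\end{proof}

\begin{example}\label{principal}
Let $\g$ be a simple Lie algebra with simple roots $\gamma_i$, and suppose that $(\beta_i,\beta_j)=(\gamma_i|\gamma_j)/(k+h^\vee)$. The principal $W$-algebra $W^k(\g)$ has the same character as $B$. The Miura map embeds it in $\pi$ for all $k\ne-h^\vee$ and depends algebraically on $k$, and for generic $k$ the screening operators annihilate its image \cite{FF,Ar}. By continuity they do so for all $k\neq -h^\vee$. Lemma \ref{upper} gives $W\simeq W^k(\g)$ and $\gr W=B$.
\end{example}

\section{Exceptional screening systems and corresponding freely generated vertex algebras}

\begin{definition}
Let $\Gamma$ be one of the groups in the table below, with Coxeter matrix $(m_{ij})$. The \emph{exceptional screening system} of type $\Gamma$ has $\theta_{ij}=2\cos(\pi/m_{ij})$ and the positive $b_i$ given in the table. We denote its $W$-algebra by $W(\Gamma)$.
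\end{definition}
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
\Gamma & b_i^2 & \text{degrees } d_1,\dots,d_\ell & c\\ \hline
H_2=I_2(5) & \text{all } \frac{1+\sqrt5}2 & 2,\ 5 & 134+60\sqrt5\\
H_3 & \text{all } \frac{1+\sqrt5}2 & 2,\ 6,\ 10 & 735+330\sqrt5\\
H_4 & \text{all } \frac{1+\sqrt5}2 & 2,\ 12,\ 20,\ 30 & 8308+3720\sqrt5\\
I_2(8) & \sqrt2-1,\ \ \sqrt2 & 2,\ 8 & 350+252\sqrt2\\
I_2(12) & \frac{\sqrt3-1}2,\ \ \frac{\sqrt3+1}2 & 2,\ 12 & 806+468\sqrt3
\end{array}
$$
The last column comes from (\ref{cc}), which reads $c=\ell+12\sum Q_iQ_j(C^{-1})_{ij}$ with $C=(-\theta_{ij})$. For $H_2,H_3,H_4$ we have $Q_i^2=2+\sqrt5$, and the entries of $C^{-1}$ add up to $3+\sqrt5$, $\frac{31}2+6\sqrt5$ and $166+72\sqrt5$ respectively.

\begin{theorem}\label{main}
Let $\Gamma$ be one of $H_2$, $H_3$, $H_4$, $I_2(8)$, $I_2(12)$.
\begin{enumerate}
\item $W(\Gamma)$ is freely generated by fields of weights $d_1,\dots,d_\ell$, whose leading terms are basic invariants of $\Gamma$.
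\item $W(\Gamma)$ is a simple vertex operator algebra, and it is unitary in the sense of \cite{DL}.
\item As a graded vertex algebra, $W(\Gamma)$ is not isomorphic to the universal $W$-algebra $W^k(\g,f)$ of an $sl_2$-triple in any finite-dimensional Lie superalgebra $\g$ with a non-degenerate even supersymmetric invariant form.
\end{enumerate}
\end{theorem}

By \cite[Section 6]{DK}, each $W(\Gamma)$ is therefore the universal enveloping vertex algebra of a non-linear Lie conformal algebra of rank $\ell$.

\begin{remark}\label{galois}
The Gram matrix $(\beta_i,\beta_j)$ has entries in $\Q(\sqrt5)$, $\Q(\sqrt2)$ or $\Q(\sqrt3)$. The Galois conjugate matrix defines a second simple freely generated algebra $W'(\Gamma)$, with the same weights and the conjugate central charge. For $H_2$ and $I_2(8)$ we recover the four values of $c$ quoted in the introduction.
\end{remark}

\begin{example}\label{dihedral}
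Let $\Gamma=I_2(m)$ with $m=5,8,12$, and $\theta=2\cos(\pi/m)$. If $m=5$, we invert $b_1$. Then in all three cases
\begin{equation}\label{b}
b_2=\theta b_1,\qquad b_1^2=(\theta^2-1)^{-1}.
\end{equation}
With $(e,f)=(1,1),\ (1,2),\ (2,1)$ for $m=5,8,12$, one checks that
\begin{equation}\label{int}
\theta b_2=b_1+b_1^{-1},\quad \theta b_2^{-1}=b_1^{-1},\quad
\theta b_1=b_2,\quad \theta b_1^{-1}=eb_2+fb_2^{-1}.
\end{equation}
These relations replace the crystallographic condition.
\end{example}

\begin{remark}
By (\ref{int}), each of the five groups preserves the free abelian group of rank $2\ell$ spanned by the vectors $b_i^{\pm1}\alpha_i$. The integers that occur form Cartan matrices of types $A_4$, $D_6$, $E_8$, $B_4$, $F_4$, in the order of the table. This reproduces the known embeddings of these groups in Weyl groups; see \cite{MP} for $H_4\subset E_8$. Both screenings $b_i\alpha_i$ and $b_i^{-1}\alpha_i$ are needed here, whereas only one of them is present in a classical Toda system.
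\end{remark}

\section{Technical results}

Throughout this section $\ell=2$, and $m,\theta,b_i$ are as in Example \ref{dihedral}. The $b_i$ are positive algebraic numbers with irrational squares.

Since $M_i(s_iP)=M_i(P)$, we can define the \emph{reflection operator} \cite{ZZ,MO}
$$
R_i(P)=\varphi_i(P)\varphi_i(s_iP)^{-1}:\ F(s_iP)\to F(P).
$$
It commutes with $\pi_i$, preserves the level, fixes the top vector, and satisfies $R_i(P)R_i(s_iP)=1$. On each level it is a rational function of $x=(\alpha_i,P)$. By (F1) it is regular for $x>0$, and
\begin{equation}\label{ord}
\det R_i|_{F_n}\ \text{ vanishes to order }p(n-rr')\text{ at }x=rb_i+r'b_i^{-1}\quad(r,r'\ge1).
\end{equation}
At $x=Q_i$ its image is the subspace $\pi_i\subset F$.

Our first aim is the braid relation. We obtain it from the action of $R_i$ on the screened vertex operators of Dotsenko and Fateev \cite{DF}.

A product $\prod_ke^{\mu_k}(t_k)$ acting on $F(P)$ equals
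$$
\Phi=\prod_kt_k^{(\mu_k,P-\rho)}\prod_{k<l}(t_k-t_l)^{(\mu_k,\mu_l)}
$$
times an operator whose matrix elements are Laurent polynomials. We integrate some of the variables, say $N$ of them, over the affine variety where all variables are distinct and non-zero. By a \emph{cycle} we mean a compact $N$-cycle in this variety with coefficients in the local system of branches of $\Phi$. Deligne's comparison of algebraic and analytic de Rham cohomology \cite{Del} gives:
\begin{enumerate}
\item[(D)] The functionals $g\mapsto\int_C\Phi g\,dt$ on regular functions, for all cycles $C$, are exactly the linear functionals which vanish on the images of the operators $\partial_{t_k}+\partial_{t_k}\log\Phi$.
\end{enumerate}

In the next two lemmas we fix $i$ and drop it from the notation. We assume that $x=(\alpha,P)$ is transcendental. Call $\mu$ \emph{dominant with labels} $(a,a')$ if $(\alpha,\mu)=ab+a'b^{-1}$ with $a,a'\in\Z_+$. Let $\mu_1,\dots,\mu_M$ be dominant with labels $(a_l,a_l')$. Denote by $\cS(P;n,n')$ the local system of operator-valued functions of distinct points $z_l\in\C^\times$ of the form
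$$
\Psi(z)=\int_C\ \prod_{l=1}^Me^{\mu_l}(z_l)\prod_{k=1}^ne^{b\alpha}(t_k)\prod_{k=1}^{n'}e^{\alpha/b}(t'_k)\ dt\,dt' .
$$
It is zero by convention if $n<0$ or $n'<0$. The target momentum is $P'=P+\sum\mu_l+(nb+n'b^{-1})\alpha$.

The tensor factor of $\Psi$ corresponding to $\alpha^\perp$ is not affected by the integration or by $R$. So in both proofs we may assume $\h=\C\alpha$. Let $h_l$ be the weight of $e^{\mu_l}$. Since the screening fields have weight one,
\begin{equation}\label{ward}
[L_k,\Psi]=\sum_l\big(z_l^{k+1}\partial_{z_l}+(k+1)h_lz_l^k\big)\Psi .
\end{equation}
The modules $F(P)$ and $F(P')$ are irreducible by (F2). Hence a solution of (\ref{ward}) is determined by its matrix element $\psi(z)$ between the top vectors. This function is homogeneous of degree $\Delta(P')-\Delta(P)-\sum h_l$.

\begin{lemma}\label{nonzero}
Let $M=1$, with labels $(a,a')$. If $0\le n\le a$ and $0\le n'\le a'$, then $\cS(P;n,n')\ne0$.
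\end{lemma}
\begin{proof}
We may assume $N=n+n'>0$ and $z_1=1$. Suppose that all the $\Psi$ vanish. Applying them to the top vector, we get $\int_C\Phi g\,dt\,dt'=0$ for every cycle $C$ and every polynomial $g$ in the functions
$$
\sigma_d=b\sum_kt_k^d+b^{-1}\sum_k(t'_k)^d,\qquad d\ge1.
$$
The functions $\sigma_1,\dots,\sigma_N$ are algebraically independent, because their Jacobian is a multiple of the Vandermonde determinant. They become dependent on the union $H$ of the hyperplanes where two variables coincide or one variable equals $1$. So some non-zero real polynomial in them vanishes on $H$. Let $g$ be an even power of it, so high that all exponents of $\Phi g$ along $H$ are positive.

By (D), $\Phi g\,dt\,dt'=d(\Phi\eta)$ for a regular algebraic form $\eta$. Applying automorphisms of $\C$ over $\overline\Q$, we get the same identity for every transcendental $x$, with the same pole orders of $\eta$. Take $x$ real and large. Integrate over $N$ nested loops in the right half-plane, which start and end at $0$ along distinct rays and go once around $1$. There are no boundary terms, since $\Phi\eta$ vanishes to high order at the ends of the loops. Hence the integral is zero.

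On the other hand, $\Phi g$ vanishes along $H$ and is single-valued near $t_k=t'_l$. So the loops can be flattened onto $[0,1]$, and the phases can be collected separately for $t$ and $t'$. This is the usual computation with nested contours (see e.g.\ \cite[Section 3]{KP}). Up to a phase, the integral becomes
$$
D(b,a,n)\,D(b^{-1},a',n')\int_{\substack{0<t_1<\dots<t_n<1\\ 0<t'_1<\dots<t'_{n'}<1}}|\Phi g|\,dt\,dt',
$$
where
$$
D(b,a,n)=\prod_{k=1}^n\frac{2\sin\big(\pi(a+1-k)b^2\big)\sin(\pi kb^2)}{\sin(\pi b^2)} .
$$
This is not zero, since $b^2\notin\Q$, $n\le a$ and $n'\le a'$. We have a contradiction.
\end{proof}

\begin{lemma}\label{duality}
Let $a=\sum a_l$ and $a'=\sum a'_l$. Then
$$
R(P')^{-1}\,\cS(P;n,n')\,R(P)=\cS(sP;a-n,a'-n').
$$
\end{lemma}
\begin{proof}
Both sides consist of solutions of (\ref{ward}) with source $F(sP)$ and target momentum $sP'$. Conjugation by $R$ does not change $\psi$. So it suffices to show that $\cS(P;n,n')$ and $\cS(sP;a-n,a'-n')$ give the same space of functions $\psi$.

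Put $N_l=(a_l+1)(a'_l+1)$. By (F1), the kernel of $\varphi(\rho+\mu_l)$ begins with a singular vector of level $N_l$. Insert this vector at $z_l$ and use the Ward identities, as in \cite{BPZ}. The screening fields contribute exact forms. The operator $L_{-1}$ becomes $\partial_{z_l}$. Each $L_{-k}$ with $k\ge2$ becomes a first order differential operator which depends only on $\Delta(P)$ and the weights $h_1,\dots,h_M$. By (F3) we obtain equations
$$
\big(\partial_{z_l}^{N_l}+\text{terms of order}<N_l\big)\psi=0,\qquad l=1,\dots,M.
$$
They do not depend on $n,n'$, and they are the same for $P$ and $sP$. Their local solution space has dimension at most $\prod N_l$.

Now choose $0\le n_l\le a_l$ and $0\le n'_l\le a'_l$. Put $P_0=P$ and $P_l=P_{l-1}+\mu_l+(n_lb+n'_lb^{-1})\alpha$. Lemma \ref{nonzero} gives a cycle $C_l$ for the data $(P_{l-1},\mu_l,n_l,n'_l)$ with non-zero top matrix element. For $|z_1|\ll\dots\ll|z_M|$ the product of the $z_lC_l$ is a cycle. The corresponding $\psi$ is
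$$
\prod_lz_l^{\Delta(P_l)-\Delta(P_{l-1})-h_l}
$$
times a power series in the $z_l/z_{l+1}$ with non-zero constant term. As $x$ is transcendental, different choices give exponents which differ modulo $\Z^M$. We have thus found $\prod N_l$ independent solutions, hence a basis.

Different pairs $(n,n')$ give different degrees of homogeneity. Therefore the functions $\psi$ coming from $\cS(P;n,n')$ are exactly the solutions of degree $\Delta(P')-\Delta(P)-\sum h_l$. The same description applies to $\cS(sP;a-n,a'-n')$.
\end{proof}

The next lemma is a non-resonance statement of a familiar kind; cf.\ \cite{CDO}.

\begin{lemma}\label{vanishing}
Let $\cY$ be the space of $M$ distinct points $u_l\in\C\setminus\{0,1\}$. Let $\mathcal K$ be a local system of finite rank on $\cY$, and let $c_1,\dots,c_M>0$. For all $\tau$ outside a countable set, $H_k(\cY,\mathcal K\otimes\prod u_l^{\tau c_l})=0$ for $k<M$.
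\end{lemma}
\begin{proof}
Let $\mathcal L$ be the dual of the twisted system, and let $j:\cY\to\overline M_{0,M+3}$ be the inclusion. Let $Z$ be the union of the boundary divisors on which some $u_l$ has a zero or a pole. On each of these divisors the non-zero orders of the $u_l$ have the same sign. So, for $\tau$ outside a countable set, the monodromy of $\mathcal L$ around it has no eigenvalue $1$. The boundary has normal crossings, hence $Rj_*\mathcal L$ vanishes on $Z$. The complement of $Z$ is proper over $(\C^\times)^M$. Therefore
$$
H^k(\cY,\mathcal L)=H^k_c\big((\C^\times)^M,R\iota_*\mathcal L\big),
$$
where $\iota:\cY\to(\C^\times)^M$ is the inclusion. The complex $R\iota_*\mathcal L[M]$ is perverse and the torus is affine. By Artin's vanishing theorem the right side is zero for $k<M$.
\end{proof}

\begin{lemma}\label{braid}
The reflection operators satisfy the braid relation
$$
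R_1(P)R_2(s_1P)R_1(s_2s_1P)\cdots=R_2(P)R_1(s_2P)R_2(s_1s_2P)\cdots,
$$
with $m$ factors on each side.
\end{lemma}
\begin{proof}
Call $P$ \emph{generic} if $(\alpha_1,P)$ and $(\alpha_2,P)$ are algebraically independent over $\Q$. Let $\mu$ be dominant for both $\alpha_1$ and $\alpha_2$. The four vectors $b_i^{\pm1}\alpha_i$ form a basis of a free abelian group $\Lambda$. If $\nu\in\Lambda$ is a sum $\gamma_1+\dots+\gamma_N$ of these vectors, let $E(P,\nu)$ be the space of all operators
$$
\int_Ce^\mu(1)\,e^{\gamma_1}(t_1)\cdots e^{\gamma_N}(t_N)\,dt
$$
on $F(P)$. For the other $\nu\in\Lambda$ put $E(P,\nu)=0$. We claim that for generic $P$
\begin{equation}\label{stable}
R_i(P+\mu+\nu)^{-1}E(P,\nu)R_i(P)=E(s_iP,\nu'),\qquad \mu+\nu'=s_i(\mu+\nu).
\end{equation}
By (D), this statement is invariant under automorphisms of $\C$ over $\overline\Q$. So it is enough to prove it for one generic $P$.

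Let $\{i,j\}=\{1,2\}$. The components of $\nu$ and $\nu'$ along $b_j^{\pm1}\alpha_j$ agree, and we may assume that they are non-negative. Let $u_1,\dots,u_M$ be the corresponding variables. By (\ref{int}) the vectors $b_j^{\pm1}\alpha_j$ are dominant for $\alpha_i$. Hence Lemma \ref{duality} applies, with $1,u_1,\dots,u_M$ in the role of the points $z_l$.

The space of all integration variables is a fibre bundle over the space $\cY$ of the $u_l$. Base and fibre are affine, so they have no homology above their complex dimensions. Thus the $N$-th twisted homology of the total space is $H_M(\cY,\mathcal H)$, where $\mathcal H$ is the $(N-M)$-th homology of the fibres. Integration along the fibres is a surjection of $\mathcal H$ onto the restriction to $\cY$ of a system $\cS=\cS(P;n,n')$. Let $\mathcal K$ be its kernel. By Fubini's theorem, $E(P,\nu)$ is the image of the composition
$$
H_M(\cY,\mathcal H)\longrightarrow H_M(\cY,\cS)\xrightarrow{\ \int du\ }\{\text{operators}\}.
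$$
The first arrow is onto if $H_{M-1}(\cY,\mathcal K)=0$.

Replace $P$ by $P+\tau\omega$, where $(\alpha_i,\omega)=0$ and $(\alpha_j,\omega)=1$. This tensors $\mathcal H$, $\cS$ and $\mathcal K$ with $\prod u_l^{\tau c_l}$, where $c_l=b_j^{\pm1}$. By Lemma \ref{vanishing} there is a generic $P$ for which the first arrow is onto, both for $(P,\nu)$ and for $(s_iP,\nu')$. For this $P$, (\ref{stable}) follows from Lemma \ref{duality}.

Let $G(P)=R_1(P)R_2(s_1P)\cdots$, with $2m$ factors. We have $(s_1s_2)^m=1$ and $E(P,0)=\C e^\mu(1)$. Apply (\ref{stable}) $2m$ times and compare top matrix elements. We get
$$
G(P+\mu)\,e^\mu(1)=e^\mu(1)\,G(P).
$$
Since $G$ preserves the level, the same holds for $e^\mu(z)$. Consequently, for dominant $\mu_l$, the operator $G(P+\sum\mu_l)$ fixes
$$
\exp\Big(\sum_{d>0}\frac1d\sum_lz_l^d\,(\mu_l)_{-d}\Big)\cdot1 .
$$
Take two linearly independent dominant vectors, each $n$ times. As the $z_l$ vary, the level $n$ components of these expressions span $F_n$. So $G=1$ on $F_n$ at all generic points, and hence identically. Together with $R_i(P)R_i(s_iP)=1$, this is the braid relation.
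\end{proof}

The second aim of this section is to move a screening operator through a product of reflection operators. For this we need to know that conjugation by $R_i$ preserves locality when expanded at large momentum.

Let $\cV=\pi\otimes\C[z,z^{-1}]$, where the second factor is a commutative vertex algebra with derivation $\partial_z$. Put $Y_P(v\otimes g)=g(z)Y_P(v,z)$. This map takes derivatives and normally ordered products in $\cV$ to those of fields.

\begin{lemma}\label{local}
Let $\xi\in\h$ with $(\alpha_i,\xi)\ne0$. For every $v\in\cV[[\eps]]$ there is $v'\in\cV[[\eps]]$ such that, for all $P$,
$$
Y_P(v)\,R_i(P+\xi/\eps)=R_i(P+\xi/\eps)\,Y_{s_iP}(v').
$$
Here matrix elements are expanded in Laurent series in $\eps$.
\end{lemma}
\begin{proof}
The set of pairs $(v,v')$ with this property is a closed $\C[[\eps]]$-submodule. It is stable under derivatives and normally ordered products. It contains $(v,v)$ for $v\in\C[z,z^{-1}]$ and for $v\in\alpha_i^\perp$. Put $y=(\alpha_i,\xi)$ and $u=\alpha_i+Q_iz^{-1}$. Then
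$$
Y_{P+\xi/\eps}(L^i)=Y_P\Big(L^i-\frac{y}{2\eps z}\,u-\frac{y^2}{4\eps^2z^2}\Big).
$$
At the reflected momentum the same formula holds with $-y$ in place of $y$. Since $R_i$ commutes with $L^i$, our set contains the pair
$$
\Big(u-\frac{2\eps z}{y}L^i,\ -u-\frac{2\eps z}{y}L^i\Big).
$$
Modulo $\eps$, the first components of these pairs generate $\cV$. The lemma follows by successive approximation.
\end{proof}

Let $w=s_2s_1s_2\cdots$ and
$$
U(P)=R_2(P)R_1(s_2P)R_2(s_1s_2P)\cdots:\ F(w^{-1}P)\to F(P),
$$
both with $m-1$ factors. Put $j=2$ if $m=5$, and $j=1$ otherwise. Then $w\alpha_j=\alpha_1$ and $b_j=b_1^{\pm1}$. Lemma \ref{braid} reads
\begin{equation}\label{br}
U(P)R_j(w^{-1}P)=R_1(P)U(s_1P).
\end{equation}
The $k$-th factor of $U(P)$ depends only on a linear function $x_k(P)$, given by
\begin{equation}\label{rec}
x_0=-(\alpha_1,P),\qquad x_1=(\alpha_2,P),\qquad x_{k+1}=\theta x_k-x_{k-1}.
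\end{equation}
The functions $x_1,\dots,x_{m-1}$ are the pairings with the positive roots other than $\alpha_1$. Fix a non-zero $\omega\in\alpha_1^\perp$. Then $x_k(\omega)\neq0$ for $1\le k<m$. Finally put $\rho'=\rho+\beta_1$.

\begin{corollary}\label{through}
There is a rational function $\kappa(\tau)$, regular at $\tau=0$, such that
$$
S_{b_1\alpha_1}\,U(\rho+\tau\omega)=\kappa(\tau)\,U(\rho'+\tau\omega)\,S_{b_1\alpha_j}.
$$
\end{corollary}
\begin{proof}
Take $P=\rho+\tau\omega$ in (\ref{br}). The operators $R_j(w^{-1}P)$ and $R_1(P)$ have images $\pi_j$ and $\pi_1$. So $U(P)$ maps $\pi_j$ into $\pi_1$. By Lemma \ref{kernel} there is an operator $K(\tau)$ with
$$
S_{b_1\alpha_1}U(\rho+\tau\omega)=K(\tau)S_{b_1\alpha_j}.
$$
It is regular at $\tau=0$, because all $x_k(\rho)$ with $1\le k<m$ are positive.

Let $v\in\pi_1$. Applying Lemma \ref{local} $m-1$ times, we find $v'\in\cV[[\eps]]$ such that, for all $P$,
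\begin{equation}\label{conj}
Y_P(v)\,U(P+\omega/\eps)=U(P+\omega/\eps)\,Y_{w^{-1}P}(v').
\end{equation}
The factors $R_1$ and $R_j$ in (\ref{br}) do not change when $P$ is shifted by $\omega/\eps$, and $R_1$ commutes with the field of $v$. Hence (\ref{br}) and (\ref{conj}) give
$$
Y_P(v')R_j(P)=R_j(P)Y_{s_jP}(v')
$$
for each coefficient of $\eps$. At $P=\rho$ this shows that $Y_\rho(v')$ preserves $\pi_j$. Apply it to the vacuum and multiply by $e^{-zT}$. We find that all coefficients of $v'$ lie in $\pi_j$.

Thus the field of $v$ commutes with $S_{b_1\alpha_1}$, and the field of $v'$ with $S_{b_1\alpha_j}$. Since the latter operator is onto, (\ref{conj}) at $P=\rho$ gives
$$
Y_{\rho'}(v)K(1/\eps)=K(1/\eps)Y_{w^{-1}\rho'}(v').
$$
Compare this with (\ref{conj}) at $P=\rho'$. We see that $K(\tau)U(\rho'+\tau\omega)^{-1}$ commutes with $\pi_1$ on $F(\rho')$. This operator preserves the level, and $F(\rho')$ is generated by its top vector. So it is a scalar $\kappa(\tau)$. The scalar is the top matrix element of $K(\tau)$, hence is regular at $0$.
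\end{proof}

\section{Proof of Theorem \ref{main}}

We begin with rank two, keeping the notation of Section 4. The argument is a determinant count in the style of Jantzen.

\begin{lemma}\label{ranktwo}
For $\Gamma=I_2(m)$ with $m=5,8,12$, we have $\gr W(\Gamma)=B$.
\end{lemma}
\begin{proof}
All factors of $U(P)$ are regular at $\rho$, and the leftmost one has image $\pi_2$. Also $U(\rho)\pi_j\subset\pi_1$. Hence $U(\rho)\pi_j\subset W$.

Consider the map $\pi_j\to\pi_1$ given by $U(\rho+\tau\omega)$ on level $n$. Both spaces have dimension $p(n)-p(n-1)$. By Corollary \ref{through}, its determinant is a non-zero constant times
$$
\frac{\det U(\rho+\tau\omega)|_{F_n}}{\kappa(\tau)^{p(n-1)}\,\det U(\rho'+\tau\omega)|_{F_{n-1}}}.
$$
The corank at $\tau=0$ is at most the order of vanishing of this function.

To compute the orders, write $x_k=rb+r'b^{-1}$, with $b=b_2$ for odd $k$ and $b=b_1$ for even $k$. By (\ref{int}), multiplication by $\theta$ sends $(r,r')$ to $(r,r+r')$ for odd $k$, and to $(r+er',fr')$ for even $k$. The initial pairs in (\ref{rec}) are $(-1,-1),(1,1)$ for $\rho$, and $(1,-1),(2,1)$ for $\rho'$. The pairs for $k=1,\dots,m-1$ are as follows.
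$$
{\small
\begin{array}{c|c|l}
m& &\\ \hline
5&\rho&(1,1)\,(2,3)\,(4,2)\,(2,3)\\
&\rho'&(2,1)\,(1,4)\,(3,3)\,(2,2)\\ \hline
8&\rho&(1,1)\,(2,3)\,(4,5)\,(2,6)\,(4,7)\,(2,5)\,(3,3)\\
&\rho'&(2,1)\,(1,4)\,(3,7)\,(2,6)\,(5,5)\,(3,4)\,(2,3)\\ \hline
12&\rho&(1,1)\,(2,3)\,(7,2)\,(5,6)\,(10,4)\,(5,8)\,(11,4)\,(6,7)\,(9,3)\,(3,5)\,(4,2)\\
&\rho'&(2,1)\,(1,4)\,(7,3)\,(6,6)\,(11,3)\,(5,8)\,(10,5)\,(5,7)\,(9,2)\,(4,4)\,(3,2)
\end{array}}
$$
By (\ref{ord}) and the regularity of $\kappa$, we have coefficientwise
$$
\sum_n\dim W_n\,q^n\ \ge\ \frac{N(q)}{\prod_{n>0}(1-q^n)^2},\qquad
N(q)=1-q-\sum_{\rho}q^{rr'}+q\sum_{\rho'}q^{rr'},
$$
where the sums run over the rows of the table. Modulo $q^{m+1}$,
$$
N(q)\equiv\begin{cases}
1-2q+q^3+2q^5,&m=5,\\
1-2q+q^3+q^5-q^6+q^7,&m=8,\\
1-2q+q^3+q^5-q^6+q^7-q^8,&m=12.
\end{cases}
$$
Over the same denominator, the character of $\Vir$ has numerator
$$
(1-q)\prod_{n>0}(1-q^n)=1-2q+q^3+q^5-q^6+q^7-q^8-q^{12}+O(q^{13}).
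$$
In each case the difference is $q^m$ modulo $q^{m+1}$. Therefore
$$
\dim W_m\ge\dim\Vir_m+1 .
$$
The right side is the dimension of the weight $m$ part of $B$. So $\gr W$ contains both basic invariants, and Lemma \ref{upper} applies.
\end{proof}

We now pass to higher rank. In the next two lemmas $\Gamma$ is any finite Coxeter group of rank $\ell\ge2$, with simple roots $\alpha_i$ and standard parabolic subgroups $\Gamma_I$.

\begin{lemma}\label{glue}
Let $a_1,\dots,a_\ell\in A^n$ satisfy $a_i-a_j\in A_i+A_j$ for all $i,j$. Then there is $a\in A^n$ with $a-a_i\in A_i$ for all $i$.
\end{lemma}
\begin{proof}
For $i\neq j$ choose $a_{ij}=a_{ji}\in(a_i+A^n_i)\cap(a_j+A^n_j)$. Consider the affine involutions $a\mapsto a_i+s_i(a-a_i)$ of $A^n$. Any two of them have a common fixed point $a_{ij}$, so they satisfy the Coxeter relations. The resulting affine action of $\Gamma$ has a fixed point, by averaging. After subtracting it, we may assume that $a_i$ is $s_i$-invariant and $a_{ij}$ is $\Gamma_{\{i,j\}}$-invariant.

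We shall use twice the following remark (cf.\ \cite{Deo}). Let $w$ be minimal in $w\Gamma_I$, and let $\gamma$ be a root of $\Gamma_I$ such that $w\gamma$ is simple. Then $\gamma$ is simple. Indeed the $w\alpha_i$, $i\in I$, are positive, and a simple root is not a positive combination of two or more distinct positive roots.

We claim that
\begin{equation}\label{transport}
w\alpha_i=\alpha_k\quad\Longrightarrow\quad wa_i\equiv a_k\pmod{A_k}.
\end{equation}
Use induction on the length of $w$. If $w\neq1$, choose $j$ with $w\alpha_j<0$. Write $w=w'v$, where $1\ne v\in\Gamma_{\{i,j\}}$ and $w'$ is minimal in its coset. By the remark, $v\alpha_i=\alpha_l$ with $l\in\{i,j\}$. Then $va_i\equiv va_{ij}=a_{ij}\equiv a_l$ modulo $A_l$. The inductive hypothesis for $w'$ gives (\ref{transport}).

By Lemma \ref{upper}(a) there is an exact sequence of $\C[X]$-modules
$$
0\to B^n\to A^n\oplus\bigoplus_iA_i^n\to\bigoplus_iA^n\to\mathcal C\to0,
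$$
whose middle map is $(a,(c_i))\mapsto(a-c_i)$. Thus $\mathcal C$ has projective dimension $\le2$. We must show that the class of $(a_i)$ in $\mathcal C$ is zero, and it suffices to show that its support has codimension $\ge3$.

Outside a subset of codimension $\ge 3$, every point of $X$ has a preimage $y$ with stabilizer $\Gamma_I$, where $I\subset\{i,j\}$ for some $i\ne j$. Define a $\Gamma$-invariant element $a\in\widehat A^n$ by taking the germ of $wa_{ij}$ at $wy$. For each $k$, the difference $a-a_k$ is $s_k$-invariant. Suppose that $s_k$ fixes $wy$, and take $w$ minimal in $w\Gamma_I$. By the remark, $w^{-1}\alpha_k=\alpha_l$ for some $l\in I$. Hence $wa_{ij}\equiv wa_l\equiv a_k$ modulo $A_k$. By (E), $a-a_k\in\widehat A_k^n$ for all $k$. So the class of $(a_i)$ vanishes at this point.
\end{proof}

\begin{lemma}\label{lift}
If $\gr(\pi_i\cap\pi_j)=A_i\cap A_j$ for all $i,j$, then $\gr W=B$.
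\end{lemma}
\begin{proof}
Counting dimensions in each weight, we get $\gr(\pi_i+\pi_j)=A_i+A_j$.

Fix a basic invariant, and choose homogeneous lifts $w_i\in\pi_i$ of it. Suppose that they agree modulo $\pi^{\ge n}$, as they do for $n=1$. Let $a_i\in A^n$ be the class of $w_i-w_1$. Then $a_i-a_j$ is the class of $w_i-w_j$, so it lies in $A_i+A_j$. Take $a$ as in Lemma \ref{glue}, of the same weight. Add to $w_i$ a lift of $a-a_i$ to $\pi_i\cap\pi^{\ge n}$. The new $w_i$ agree modulo $\pi^{\ge n+1}$. The filtration is finite in each weight, so eventually all $w_i$ coincide and lie in $W$.
\end{proof}

The algebra $\pi_i\cap\pi_j$ is the tensor product of the $W$-algebra of the pair $\beta_i,\beta_j$ with a Heisenberg algebra. For $H_3$ and $H_4$ we have $m_{ij}\in\{2,3,5\}$. The hypothesis of Lemma \ref{lift} is obvious for $m_{ij}=2$. It follows from Example \ref{principal} for $m_{ij}=3$, and from Lemma \ref{ranktwo} for $m_{ij}=5$. This proves part 1 of Theorem \ref{main}.

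For part 2 we use positivity of the free boson on the real line. The idea comes from \cite{BS}, and it was applied to $W_3$ in \cite{CTW}.

\begin{lemma}
$W(\Gamma)$ is unitary and simple.
\end{lemma}
\begin{proof}
The form on $\sum\mathbb R\alpha_i$ is negative definite. Let $v\mapsto\bar v$ be the antilinear automorphism of $\pi$ fixing the $\alpha_i$. It fixes $L$ and all $L^i$, so it preserves $W$.

For $a,a'\in\h$ and $z,z'$ in the upper half-plane, the two-point function is
$$
\frac{(\bar a,a')}{(\bar z-z')^2}=-(\bar a,a')\int_0^\infty k\,e^{\sqrt{-1}\,k(z'-\bar z)}\,dk .
$$
Its derivatives at $z=z'=\sqrt{-1}$ therefore form a positive definite Hermitian matrix. By Wick's theorem, the two-point function of $\bar u$ at $-\sqrt{-1}$ and $v$ at $\sqrt{-1}$ is a positive definite Hermitian form on $\pi$. For $u,v$ of weight $\Delta$ it equals $(-4)^{-\Delta}\bar u_{(2\Delta-1)}v$.

Since $W_0=\C$ and $W_1=0$, the algebra $W$ has a normalized invariant bilinear form \cite{Li}, and it is spanned by the derivatives of its quasi-primary vectors. On quasi-primary vectors of weight $\Delta$ the form is $(u,v)=(-1)^\Delta u_{(2\Delta-1)}v$. So $(\bar u,v)$ is positive definite on them. The $sl_2$ relations then show that it is positive definite on $W$, which is unitarity. A proper ideal is graded and does not contain the vacuum. It therefore lies in the radical of the form, and is zero.
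\end{proof}

It remains to prove part 3. The algebra $W^k(\g,f)$ is freely generated, with one field of weight $d$ for each irreducible $sl_2$-summand of $\g$ of dimension $2d-1$, of the same parity \cite{KW}. Suppose that it is isomorphic to $W(\Gamma)$. Then $\g$ is even, and its summands have dimensions $2d_i-1$. They are pairwise non-isomorphic, so the invariant form is non-degenerate on every ideal. Hence $\g$ is reductive. It has no trivial summand and only one of dimension $3$, so it is simple. But its dimension is $12$, $33$, $124$, $18$ or $26$, and no simple Lie algebra has such a dimension. Theorem \ref{main} is proved.

\section{Classification of screening systems and their $W$-algebras}

The $W$-algebra of a screening system is the tensor product of those of its indecomposable components. The following converse to Theorem \ref{main} therefore determines all of them.

\begin{theorem}\label{converse}
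Let $W$ be the $W$-algebra of an indecomposable screening system. Then either $W=\Vir$, or, after inverting some $b_i$ and renumbering, one of the following holds.
\begin{enumerate}
\item The Gram matrix is proportional to that of the simple roots of a simple Lie algebra $\g$, and $W\simeq W^k(\g)$ as in Example \ref{principal}.
\item The Gram matrix is that of an exceptional system or of its Galois conjugate, and $W$ is $W(\Gamma)$ or $W'(\Gamma)$.
\end{enumerate}
\end{theorem}

We may assume $\ell\ge2$. The proof takes three lemmas.

Let $\mathcal R$ be the set of non-isotropic $\alpha\in\h$ with $\gr W\subset A_\alpha$. It contains the $\beta_i$. Let $G$ be the group generated by the reflections $s_\alpha$, $\alpha\in\mathcal R$. Its Zariski closure fixes $\gr W$ pointwise, and hence preserves $\mathcal R$.

\begin{lemma}\label{infinite}
If the system is indecomposable and $G$ is infinite, then $W=\Vir$.
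\end{lemma}
\begin{proof}
An invariant subspace either contains $\beta_i$ or is orthogonal to it. So $G$ acts irreducibly. The Lie algebra $\mathfrak s\subset\so(\h)=\Lambda^2\h$ of its closure is therefore non-zero and acts semisimply on $\h$.

Let $\alpha\in\mathcal R$. Conjugation by $s_\alpha$ splits $\mathfrak s$ as $\mathfrak k\oplus\mathfrak p$, where $\mathfrak k\alpha=0$ and $\mathfrak p=\alpha\wedge\mathfrak s\alpha$. Hence $\uu_\alpha=\C\alpha+\mathfrak s\alpha$ is $\mathfrak s$-stable, and
$$
\Lambda^2\uu_\alpha=\mathfrak p+[\mathfrak p,\mathfrak p]\subset\mathfrak s .
$$
Suppose that $\mathfrak s\alpha\ne0$. The algebra $\Lambda^2\uu_\alpha$ maps $\h$ into $\uu_\alpha$, so it kills an $\mathfrak s$-stable complement. That complement is then orthogonal to $\uu_\alpha$. Thus $\uu_\alpha$ is non-degenerate and $\so(\uu_\alpha)\subset\mathfrak s$.

Fix such an $\alpha$, and let $\gamma\in\mathcal R$. If $\mathfrak s\gamma=0$, then $\gamma\perp\uu_\alpha$. Otherwise, the orthogonal projection onto $\uu_\alpha$ is self-adjoint and commutes with $\so(\uu_\gamma)$, so it is $0$ or $1$ on $\uu_\gamma$. In both cases $\gamma$ lies in $\uu_\alpha$ or in $\uu_\alpha^\perp$. By indecomposability $\uu_\alpha=\h$. Hence $\mathfrak s=\so(\h)$, and $\mathcal R$ contains all non-isotropic vectors.

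Let $a\in\gr W$, and let $u_1,\dots,u_\ell$ be an orthonormal basis. Apply Lemma \ref{upper}(a) to a dihedral group of large order in the plane of $u_1,u_k$. We find that $a$ is a differential polynomial in $u_1^2+u_k^2$ and the remaining variables. Doing this for $k=2,\dots,\ell$ gives
$$
a(u_1,\dots,u_\ell)=a\Big(\sqrt{u_1^2+\dots+u_\ell^2},\,0,\dots,0\Big).
$$
Since $a(u_1,0,\dots,0)$ is a differential polynomial in $u_1^2$, we get $a\in\gr\Vir$.
\end{proof}

\begin{lemma}\label{integral}
Let $\ell=2$, $\theta=\theta_{12}$ and $W\ne\Vir$. Then
$$
\theta b_2^{\pm1}\in\Z_+b_1+\Z_+b_1^{-1},\qquad \theta b_1^{\pm1}\in\Z_+b_2+\Z_+b_2^{-1}.
$$
\end{lemma}
\begin{proof}
Let $\gamma=b_2^{\pm1}\alpha_2$, and suppose that $(\alpha_1,\gamma)\notin\Z_+b_1+\Z_+b_1^{-1}$. By (F1), $F(\rho+\gamma)\simeq M_1(\rho+\gamma)$. Let $|\gamma\rangle$ be its top vector. Let $a$ span $\alpha_1^\perp$, and let $\pi_a$ be the Heisenberg algebra that it generates. Note that $(a,\gamma)\neq0$.

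For a partition $I$ with parts $\ge2$, let $L_{-I}$ be the corresponding ordered product of modes of $L$. Since $L-L^1\in\pi_a$, the PBW theorem shows that each element of $\pi_1$ is uniquely a sum $\sum L_{-I}v_I$ with $v_I\in\pi_a$. Likewise each element of $F(\rho+\gamma)$ is uniquely a sum $\sum L_{-I}L_{-1}^kv_{I,k}$, with $v_{I,k}$ in the $\pi_a$-module generated by $|\gamma\rangle$.

The operator $S_\gamma$ commutes with $L$. By skew-symmetry,
$$
S_\gamma\sum_IL_{-I}v_I=\sum_{I}\sum_{k\ge0}\frac{(-1)^{k+1}}{k!}\,L_{-I}L_{-1}^k\,(v_I)_{(k)}|\gamma\rangle .
$$
If this vanishes, then $(v_I)_{(k)}|\gamma\rangle=0$ for all $I$ and all $k\ge0$. So $e^\gamma(z)v_I$ has no pole. This means that the polynomial $v_I$ is invariant under the substitution $a_{-n}\mapsto a_{-n}-(a,\gamma)z^{-n}$, for all $z$. These translations span all directions, so $v_I$ is constant. Hence $W=\Vir$, a contradiction. The second statement follows by symmetry.
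\end{proof}

\begin{lemma}\label{pairs}
Suppose in addition that $\theta\ne0$ and that $s_1s_2$ has finite order $m$. Then $\theta=b_1^{\pm1}b_2^{\pm1}$ for some choice of signs. Moreover, either $\theta^2\in\{1,2,3\}$, or $m\in\{5,8,12\}$ and (\ref{b}) holds after inverting some $b_i$ and renumbering.
\end{lemma}
\begin{proof}
The number $\theta^2$ is a Galois conjugate of $4\cos^2(\pi/m)$. Let $v_i$ be the column vector $(b_i,b_i^{-1})$. By Lemma \ref{integral} there are $2\times2$ matrices $M,N$ over $\Z_+$ with
$$
Mv_1=\theta v_2,\qquad Nv_2=\theta v_1 .
$$
So $Z=NM$ has the eigenvector $v_1$, with eigenvalue $\theta^2$.

\smallskip\noindent\emph{Case 1: $\theta^2\in\Q$.} Then $\theta^2\in\{1,2,3\}$. If $b_1^2\notin\Q$, then $Z=\theta^2$ is scalar. So $M$ has a non-negative inverse and is a monomial matrix. Its two non-zero entries have product $\theta^2$, so one of them is $1$, as required.

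If $b_1^2\in\Q$, then $b_1^2>0$. Changing the signs of the $\alpha_i$, we can make $b_1,b_2,\theta$ positive. By symmetry assume that $b_1^{-1}$ is the least of the four numbers $b_i^{\pm1}$. Since $\theta<2$, the sum $\theta b_1^{-1}=ab_2+a'b_2^{-1}$ has $a+a'=1$, as required.

\smallskip\noindent\emph{Case 2: $\theta^2\notin\Q$.} Then $\theta^2$ is quadratic, so $m=5,8,10$ or $12$, and accordingly
$$
(\tr Z,\det Z)=(3,1),\ (4,2),\ (5,5),\ (4,1).
$$
The matrix $Z$ is not triangular, so $Z_{11}Z_{22}>\det Z$. Thus $Z_{11}$ and $Z_{22}$ are at most $3$, and they are not both equal to $3$. As $\det Z$ is $1$ or a prime, one of $M,N$ has determinant $\pm1$. Renumbering and inverting $b_2$ if necessary, we may assume
$$
M=\begin{pmatrix}a&a'\\ d&d'\end{pmatrix},\qquad ad'-a'd=1 .
$$

Put $t=b_1^2$. Then $\theta^2t=Z_{11}t+Z_{12}$ and $\theta^2=Z_{21}t+Z_{22}$. So $t$ is irrational, with minimal polynomial proportional to $Z_{21}t^2+(Z_{22}-Z_{11})t-Z_{12}$. Multiplying the two rows of $Mv_1=\theta v_2$ gives
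$$
(at+a')(dt+d')=\theta^2t=Z_{11}t+Z_{12}.
$$
Hence there is $\kappa\in\Q$ with
$$
ad=\kappa Z_{21},\qquad a'd'=(1-\kappa)Z_{12},\qquad 2a'd+1=(1-\kappa)Z_{11}+\kappa Z_{22}.
$$
If $a'd>0$, all entries of $M$ are positive, so $0<\kappa<1$. The right side of the last equation is then less than $3$, which is impossible. Therefore $a=d'=1$ and $a'd=0$. Inverting both $b_i$ if necessary, we have $d=0$.

It follows that $b_2=\theta b_1$, $\kappa=0$, $Z_{11}=1$, $Z_{12}=a'$ and $t=a'/(\theta^2-1)$. Moreover
$$
a'Z_{21}=\tr Z-\det Z-1=1,\ 1,\ -1,\ 2\qquad\text{for }m=5,8,10,12 .
$$
So $m\neq10$. If $a'=1$ we have (\ref{b}). In the remaining case $m=12$ and $a'=2$. Then $b_2^2=2\theta^2/(\theta^2-1)=\theta^2-1$, and (\ref{b}) holds for the pair $(b_2^{-1},b_1^{-1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
Suppose that $W\neq\Vir$. By Lemma \ref{infinite} the group $G$ is finite. In particular each $s_is_j$ has finite order. So $\theta_{ij}$ is real, and for $i\neq j$ the plane of $\beta_i,\beta_j$ is non-degenerate. The $W$-algebra of this pair is larger than its Virasoro subalgebra, since otherwise $\mathcal R$ would contain all non-isotropic vectors of the plane. Thus Lemma \ref{pairs} applies to every edge of the graph.

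The hypotheses and the conclusion are invariant under automorphisms of $\C$. Applying one, we may assume that one of the following holds:
\begin{enumerate}
\item[(i)] $b_i^2>0$ for all $i$;
\item[(ii)] all $\theta_{ij}^2$ are rational, and $b_1^4\notin\Q_{>0}$.
\end{enumerate}
Indeed, if some $\theta_{ij}^2$ is irrational, we can make it larger than $1$, and then $b_i^2>0$ by (\ref{b}). If $b_1^4\in\Q_{>0}$, we can make $b_1^2$ positive, because $b_1^2\notin\Q_{<0}$. Positivity propagates along the edges, since $\theta_{ij}=b_i^{\pm1}b_j^{\pm1}$.

Choose a spanning tree. Moving along it, invert the $b_j$ and change the signs of the pairs $(b_j,\alpha_j)$ so that $\theta_{ij}=(b_j/b_i)^{\pm1}>0$ on its edges. All ratios $b_j/b_i$ are then positive. On any other edge, $\theta_{ij}$ is $(b_j/b_i)^{\pm1}$ or $(b_ib_j)^{\pm1}$. The second expression is positive in case (i), and it cannot occur in case (ii). So $\theta_{ij}>0$ on every edge. In case (i), an irrational $\theta_{ij}^2$ exceeds $1$ by (\ref{b}), so it is the larger of its two conjugates.

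We conclude that $\theta_{ij}=2\cos(\pi/m_{ij})$ with $m_{ij}\in\{2,3,4,5,6,8,12\}$ for $i\ne j$. Thus $\h$ is the geometric representation of a Coxeter group. This representation is faithful, so the group is finite and its graph is a tree.

If no $m_{ij}$ is $5$, $8$ or $12$, the numbers $2(\beta_i,\beta_j)/(\beta_i,\beta_i)=-\theta_{ij}b_j/b_i$ form a Cartan matrix of finite type, and Example \ref{principal} applies. Otherwise the group is $H_2$, $H_3$, $H_4$, $I_2(8)$ or $I_2(12)$. The $b_i$ are then fixed, up to inversion, by (\ref{b}) on the exceptional edge and by $b_j=b_i$ on the other edges. They are those of the table in Section 3.
\end{proof}

\begin{remark}
Theorem \ref{converse} concerns algebras given by exponential screening operators. It does not cover momenta of non-negative rational norm, for which Lemma \ref{kernel} can fail, and we do not claim a classification of all non-linear Lie conformal algebras. Theorem \ref{main} shows that such a classification must go beyond quantum Hamiltonian reduction in each of the ranks $2$, $3$ and $4$, even if the enveloping vertex algebra is required to be simple and unitary.
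\end{remark}

\end{document}
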